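\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\renewcommand{\H}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Random data blow-up for the Kirchhoff equation]{Blow-up with positive probability\\ for the Kirchhoff wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Kirchhoff's original, unforced wave equation on the torus, for data whose travelling-wave amplitudes are independent Gaussians. For each $1<s<\frac76$ we choose the variances so that the problem is almost surely locally well-posed in $\H^s$, while the $\H^s$ norm blows up in finite time with positive probability. The moment of blow-up can be read off from the tension. A second choice of variances makes blow-up instantaneous with probability one. Both results come from an energy cascade through arbitrarily many octaves that takes place for every choice of phases.
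\end{abstract}

\maketitle

\section{Introduction}

A string becomes longer when it vibrates, and so it becomes tighter. Kirchhoff's model for this effect, posed on $\T^d=(\R/2\pi\Z)^d$ with $d\geq1$, is
\begin{equation}\label{K}
\tfrac{d}{dt}q=p,\qquad \tfrac{d}{dt}p=c^2\Delta q,\qquad c^2=1+\|\nabla q\|_{L^2}^2 .
\end{equation}
Its Hamiltonian is $H=\frac12\|p\|^2+\frac12\|\nabla q\|^2+\frac14\|\nabla q\|^4$. We consider real functions of mean zero and write $u=(q,p)\in\H^s=H^s\times H^{s-1}$. The energy space $\H^1$ is scaling critical, so every $s>1$ is subcritical.

Analytic data give global solutions \cite{Bernstein}, and \eqref{K} is locally well-posed for $s\geq\frac32$; see \cite{AP}. Below $\frac32$, Ghisi and Gobbino \cite{GGgap} constructed global solutions for very lacunary data. Much more is known when $c^2$ is replaced by Pohozaev's law $(1\pm\|\nabla q\|^2)^{-2}$, which has infinitely many conserved quantities \cite{Poh,BM}. Campos, Killip, and Vi\c{s}an \cite{CKV} used these to show that, for this law and every $s\geq1$, bounded and equicontinuous sets of smooth data in $\H^s$ remain so on bounded time intervals. They single out the well-posedness of \eqref{K} at low regularity as the foundational open question.

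When deterministic estimates are unavailable, one hopes that the bad solutions need specially aligned phases, which random data will not have. This hope has been realized for many wave equations, even below the scaling exponent \cite{BT1,BT2,Bringmann}. We show that it fails for \eqref{K}, and that it does so above the scaling exponent.

A state is a superposition of waves travelling at the current speed $c$. Their amplitudes are
\begin{equation}\label{v}
v_n=\tfrac1{\sqrt2}\bigl(|n|\hat q_n+\tfrac ic\hat p_n\bigr),\qquad n\in\Z^d\setminus\{0\}.
\end{equation}
The amplitudes determine $q$, hence $c$, hence $p$. Our random data are
\begin{equation}\label{data}
v_n(0)=a_ng_n,\qquad a_n>0,\qquad \sum|n|^{2s-2}a_n^2<\infty,
\end{equation}
where the $g_n$ are independent standard complex Gaussians. The resulting law has full support in $\H^s$, and all the phases are independent and uniform.

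\begin{theorem}\label{T:1}
Let $d\geq1$ and $1<s<\frac76$. The $a_n$ in \eqref{data} can be chosen so that the following hold almost surely.

{\upshape(a)} There is a solution $u$ of \eqref{K} that lies in $C(\R;\H^\sigma)$ for all $\sigma<s$. Any solution in $L^\infty(I;\H^\sigma)$ with the same data, for any $\sigma>1$ and any interval $I\ni0$, agrees with $u$.

{\upshape(b)} If $\min_{[0,T]}c^3>c(0)$, then $u\in C([0,T];\H^s)$. This is the case for all small $T>0$.

{\upshape(c)} If $\min_{[0,T]}c^3<c(0)$, then $\sup_{0\leq t\leq T}\|u(t)\|_{\H^s}=\infty$.

\noindent Moreover, the hypothesis of {\upshape(c)} holds for $T=2$ with positive probability.
\end{theorem}

Thus the solution leaves $\H^s$ when the tension drops below an explicit level. By changing the variances, we can remove the interval of regularity altogether.

\begin{theorem}\label{T:2}
Let $d\geq1$ and $1<s<\frac76$. The $a_n$ can also be chosen so that, almost surely, Theorem~\ref{T:1}{\upshape(a)} holds and there is no solution in $L^\infty([0,T];\H^s)$ for any $T>0$.
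\end{theorem}

In particular, the analogue of \cite[Theorem~1.2]{CKV} for Kirchhoff's own law is false, even almost surely. We should be clear about the limits of these results. The variances are highly lacunary, and we do not claim that $\frac76$ is sharp. The solution survives in every weaker space. We prove nothing about blow-up from data in $\H^{3/2}$.

The closest earlier work on singularities is that of Ghisi and Gobbino \cite{GGroad,GGbill}. They obtain blow-up by shadowing heteroclinic orbits, using an external force and a specially designed tension law. For \eqref{K} itself, Baldi, Giuliani, Guardia, and Haus \cite{BGGH} found small chaotic oscillations of Sobolev norms. Both constructions select particular trajectories. We know of no earlier result for \eqref{K} in which Sobolev norms become infinite on a set of data of positive measure. For other equations, see \cite{OT} on probabilistic ill-posedness and \cite{OAI} on stable blow-up for a supercritical Schr\"odinger equation.

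Our mechanism is \emph{autoresonance}: a nonlinear oscillator swept slowly through a resonance locks its phase to the driver and then absorbs energy from it \cite{FF,YF}. We take a standing oscillation at a high frequency $N$, together with weak travelling waves near $2N,4N,\dots,2^LN$. The low modes change the tension slowly, and this sweeps the second harmonic of each wave through the frequency of the next. The waves lock one after another. Theorem~\ref{T:cascade} shows that their energies follow the minimizer of an explicit convex function, whatever the phases. The coupling responsible is a three-wave resonance of the kind found by Baldi and Haus \cite{BH}; for Pohozaev's law it cancels \cite{HM}.

The main difficulty is that $L$ must be arbitrarily large. An energy estimate loses a fixed power of the small parameter at each resonance, and so reaches only boundedly many octaves. We avoid this loss by proving that each normal mode of the locked chain keeps its action during most of the passage.

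\subsection*{Organization of the paper}
Section~\ref{S:2} fixes notation and records two elementary lemmas. In Section~\ref{S:3} we state the cascade theorem and reduce it to a slowly varying Hamiltonian system with $L$ degrees of freedom. Section~\ref{S:4} describes the equilibria of that system. Section~\ref{S:5} shows that solutions follow them. Theorems~\ref{T:1} and~\ref{T:2} are proved in Section~\ref{S:6}, by placing chains at widely separated scales as in the lacunary constructions of \cite{GGgap}.

\section{Notation and Preliminaries}\label{S:2}

We fix $1<s<\frac76$ and set $\gamma=2s-2\in(0,\frac13)$. Fourier coefficients are unitary, $P_{\leq M}$ is the projection onto $|n|\leq M$, and
\[
\|u\|_{\H^s}^2=\sum|n|^{\gamma}\bigl(|n|^2|\hat q_n|^2+|\hat p_n|^2\bigr).
\]
It follows from \eqref{v} that
\begin{equation}\label{norms}
2\sum|n|^\gamma|v_n|^2\leq\|u\|_{\H^s}^2\leq2c^2\sum|n|^\gamma|v_n|^2 .
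\end{equation}

\begin{definition}
A \emph{solution} is a function $u\in L^\infty_{\rm loc}(I;\H^1)$ whose Fourier coefficients are absolutely continuous and satisfy \eqref{K} almost everywhere.
\end{definition}

Data with finitely many nonzero amplitudes give a finite-dimensional Hamiltonian system. The solution is then global and analytic in time.

\begin{lemma}\label{L:compare}
{\upshape(a)} For any solution,
\[
|v_n(t)|+|v_{-n}(t)|\leq C\exp(C|n||t|)\bigl(|v_n(0)|+|v_{-n}(0)|\bigr),
\]
where $C$ depends only on $\sup c$.

{\upshape(b)} Fix $M,T,\tau>0$ and a compact set of amplitudes $(v_n)_{|n|\leq M}$. There is $\beta>0$ with the following property. Let $u$ be a solution on an interval $0\in I\subset[-T,T]$ whose initial amplitudes with $|n|\leq M$ lie in this set, and let $u^\flat$ be the solution with only these amplitudes. If $\sup_I\|P_{>M}u\|_{\H^1}\leq\beta$, then $\sup_I\|P_{\leq M}u-u^\flat\|_{\H^1}\leq\tau$.
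\end{lemma}

\begin{proof}
For (a), apply Gronwall's inequality to $(|n|\hat q_n,\hat p_n)$. In (b), $P_{\leq M}u$ solves the ODE for $u^\flat$, with errors $O(\beta^2)$ in the data and in the vector field.
\end{proof}

By Williamson's theorem, a positive definite quadratic Hamiltonian can be written as $\sum\omega_i|y_i|^2$ in canonical complex coordinates. We call the $\omega_i$ its frequencies and the $y_i$ its normal modes. The constants in the next lemma do not depend on the sizes of the $\omega_i$.

\begin{lemma}\label{L:quad}
{\upshape(a)} If two positive definite quadratic Hamiltonians agree within a factor $\Lambda$, then so do their ordered frequencies, and so do the forms $\sum|y_i|^2$.

{\upshape(b)} Suppose $|\omega_i-\omega_k|\gtrsim\max(\omega_i,\omega_k)$ for $i\neq k$. Let $P$ be a complex quadratic form with $|P|\leq\tau\sum\omega_i|y_i|^2$ and $\tau$ small. Then a symplectic matrix $\mathrm{Id}+O(\tau)$, holomorphic in $P$, brings $\sum\omega_iy_i\bar y_i+P$ to the form $\sum\omega_i'y_i\bar y_i$, with $\omega_i'=\omega_i(1+O(\tau))$.
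\end{lemma}

\begin{proof}
Frequencies are monotone functions of the form \cite{BJ}. If the form has matrix $A=S^TDS$, with $S$ symplectic and $D$ in normal form, then $J^TA^{-1}J=S^TD^{-1}S$. So $S^TS$ is the geometric mean of $A$ and $J^TA^{-1}J$. This mean is monotone in both arguments \cite[Chapter~4]{Bhatia}, which proves (a).

In (b), the entries of $P$ are $O(\tau\sqrt{\omega_i\omega_k})$. Consider matrices whose entries are $O\bigl(\min\{\omega_i/\omega_k,\omega_k/\omega_i\}^{1/2}\bigr)$. They form an algebra, which acts boundedly on forms with entries $O(\sqrt{\omega_i\omega_k})$. The homological equation divides by $\omega_i\pm\omega_k$, so it maps such forms boundedly into this algebra. The implicit function theorem in these norms gives the claim.
\end{proof}

\section{A dyadic chain of waves}\label{S:3}

Fix a solution $u^\flat$ supported in $|n|\leq M$, with speed $c_\flat$, and put $\kappa_\flat=c_\flat^{-3}\in(0,1]$. Fix also $h>0$, $\zeta\in(0,1)$ and an integer $L\geq1$, and set
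\[
\eta=\zeta L^{-2},\qquad \delta_0=0,\qquad \delta_j=1+j\eta\quad(j\geq1).
\]
For large integers $N$, let
\begin{equation}\label{scales}
\eps=hN^{-\gamma},\qquad \Omega=N\eps,\qquad \lambda_j=\lfloor2^jN(1+\eps\delta_j)\rfloor\quad(0\leq j\leq L).
\end{equation}
We identify $\lambda_j$ with $(\lambda_j,0,\dots,0)\in\Z^d$ and call the pair of modes $\pm\lambda_j$ \emph{line $j$}. Since $\gamma<\frac13$, we have $\Omega\geq\eps^{-2}$ for large $N$. This inequality is the reason for the restriction $s<\frac76$.

Let $u$ be the solution whose initial amplitudes are those of $u^\flat$, together with
\[
v_{\lambda_j}=\sqrt\eps\,\alpha_j\quad(0\leq j\leq L),\qquad v_{-\lambda_0}=\sqrt\eps\,\alpha_- .
\]
We want to follow the rescaled energies $\mathsf E_j=\eps^{-1}c\,(|v_{\lambda_j}|^2+|v_{-\lambda_j}|^2)$. The relevant parameters do not involve the phases of the $\alpha$'s. They are
\[
F=c_\flat(0)(|\alpha_0|^2+|\alpha_-|^2),\qquad C_0=c_\flat(0)(|\alpha_0|^2-|\alpha_-|^2),
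\]
and $C_j=c_\flat(0)|\alpha_j|^2$ for $j\geq1$. We write $\E=F+\sum_{j\geq1}C_j$. Our standing hypothesis is
\begin{equation}\label{hyp}
(1+3\zeta)|C_0|<F\qquad\text{and}\qquad 0<C_j<\min\bigl\{\eta,\tfrac F{L+1}\bigr\}\quad(1\leq j\leq L).
\end{equation}

For $0<\kappa\leq1$, let $E^*(\kappa)$ minimize
\begin{equation}\label{K0}
K_0=\sum_{j=0}^L\bigl(\delta_jE_j+\tfrac\kappa8E_j^2\bigr)
\end{equation}
subject to $\sum E_j=\E$ and $E_j\geq C_j$ for $j\geq1$. With $\mu=\frac\kappa4E_0^*$, we have
\[
E_j^*=\max\bigl\{C_j,\tfrac4\kappa(\mu-\delta_j)\bigr\}\qquad(j\geq1).
\]
The function $\mu(\kappa)$ is piecewise affine, with slope at least $F/(4L+4)$. By \eqref{hyp}, the quantities $\mu-\delta_j-\frac\kappa4C_j$ are therefore strictly increasing in $\kappa$ and strictly decreasing in $j$. So the lines start to fill in order, line $j$ at
\begin{equation}\label{kj}
\kappa_j=\frac{4\,[1+\frac12\eta j(j+1)]}{\E-\sum_{i\geq j}C_i-jC_j}.
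\end{equation}
We use \eqref{kj} also for $j=L+1$, with $C_{L+1}=0$. If $\frac4F(1+3\zeta)\leq1$, then
\[
\tfrac4F<\kappa_1<\dots<\kappa_{L+1}\leq\tfrac4F(1+3\zeta)
\qquad\text{and}\qquad E_L^*(\kappa_{L+1})=4\eta/\kappa_{L+1}.
\]
For $\kappa\leq\kappa_{L+1}$ we also have $E_0^*\geq F/(1+3\zeta)>|C_0|$.

\begin{theorem}[Cascade]\label{T:cascade}
As $N\to\infty$, the following hold uniformly in the phases of the $\alpha$'s.

{\upshape(a)} On bounded time intervals, $P_{\leq M}u\to u^\flat$ and the $\mathsf E_j$ stay bounded.

{\upshape(b)} Assume \eqref{hyp} and $\frac F4\kappa_\flat\leq1$ on $[0,T]$. Then $\mathsf E_0\to F$ and $\mathsf E_j\to C_j$ for $j\geq1$, uniformly on $[0,T]$.

{\upshape(c)} Assume \eqref{hyp}, and that $(F,C_0,\dots,C_L)$ avoids a null set depending only on $\zeta$ and $L$. Suppose $\frac F4\kappa_\flat<1$ on $[0,t')$ with $t'>0$, and that $\frac F4\kappa_\flat$ rises from $1$ to $1+3\zeta$ on $[t',t'']$ with positive derivative. Define $t_*\in(t',t'']$ by $\kappa_\flat(t_*)=\kappa_{L+1}$. Then
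\[
\mathsf E_j(t)\to E_j^*(\kappa_\flat(t))\quad\text{uniformly on $[0,t_*]$.}
\]
In particular, $\mathsf E_L(t_*)\to4\eta\,c_\flat(t_*)^3$.
\end{theorem}

A fraction of order $L^{-2}$ of the energy is thus moved up by $L$ octaves. From here to the end of Section~\ref{S:5}, constants may depend on all the data fixed above, but not on $N$.

We first average over the fast oscillation. Below, $Y$ denotes the low modes, $c=c(Y)$ is the speed they alone would produce, and $\kappa=c^{-3}$. For $\xi\in\mathbb C^L$ and $j\geq1$, set
\[
I_j=|\xi_j|^2,\qquad E_j=C_j+2I_j,\qquad \mathsf b_j=2\xi_j\sqrt{C_j+I_j},
\]
and let $E_0=\E-\sum_{j\geq1}E_j$ and $\mathsf b_0=(E_0^2-C_0^2)^{1/2}$.

\begin{proposition}\label{P:reduce}
Theorem~\ref{T:cascade}{\upshape(a)} holds. Under \eqref{hyp}, there are variables $(Y,\xi)$ with $Y=u^\flat+O(\eps)$, $\mathsf E_j=E_j+O(\eps)$ and $\xi(0)=O(\eps)$ that satisfy
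\begin{equation}\label{reduced}
\dot\xi_j=-i2^j\Omega\,\frac{\partial K}{\partial\bar\xi_j}+O(\eps^{10}),\qquad \dot Y=V(Y)+O(\eps^2),
\end{equation}
on bounded time intervals, for as long as $E_0-|C_0|\gtrsim1$. Here
\begin{equation}\label{Kform}
K=c\Bigl[K_0+\eps G(I,Y)-\tfrac3{32}\eps\kappa^2\sum_{j=1}^L\Re\bigl(\mathsf b_{j-1}^2\bar{\mathsf b}_j\bigr)+\eps^2K_2(\xi,Y)\Bigr].
\end{equation}
The functions $V$, $G$ and $K_2$ are real-analytic, with bounds and radii of analyticity independent of $N$.
\end{proposition}

\begin{proof}
Split $u$ into its low part and its high part $(q^\sharp,p^\sharp)$. Rescale $q^\sharp$ by $\sqrt c$ and $p^\sharp$ by $1/\sqrt c$. This becomes a canonical transformation if we also shift the low momenta by $-\frac12\la p^\sharp,q^\sharp\ra\nabla\log c=O(\eps/N)$. Define
\[
W_j^\pm=\Bigl(\frac{2^jN}{2\eps\lambda_j}\Bigr)^{1/2}\Bigl(\sqrt c\,\lambda_j\hat q_{\pm\lambda_j}+\frac{i}{\sqrt c}\hat p_{\pm\lambda_j}\Bigr),\qquad b_j=2W_j^+W_j^- .
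\]
During this proof, $E_j$ means $|W_j^+|^2+|W_j^-|^2$, while $\E=\sum E_j$ and $B=\sum\Re b_j$. The Poisson bracket is $\{\,,\}_Y+\frac N\eps\{\,,\}_W$, where $\{f,g\}_W$ is the derivative of $f$ along $\dot W_j^\pm=-i2^j\partial g/\partial\bar W_j^\pm$. Since $1/N\leq\eps^3$,
\[
H=H_\flat(Y)+\eps c\,\E+\eps^2c\,(P_0+\eps P_1)+O(\eps^4),
\]
where $H_\flat$ is the Hamiltonian of the low modes and
\[
P_0=\sum\delta_jE_j+\tfrac\kappa4(\E+B)^2,\qquad P_1=\tfrac\kappa2(\E+B)\sum\delta_j(E_j+\Re b_j).
\]
Every term depends on $W$ only through the $E_j$ and $b_j$. So each $|W_j^+|^2-|W_j^-|^2$ is conserved, and it equals $C_j+O(\eps)$.

The $W$-flow of $\E$ is periodic. Let $D$ denote differentiation along it and $\la\cdot\ra$ the average. We apply one-phase averaging; compare \cite{Neishtadt}. A term $\eps^mcP$ is replaced by its average using the generating function $\eps^m\chi/N$, where $D\chi=P-\la P\ra$ and $\la\chi\ra=0$. The new terms have size $O(\eps^{m+1})$. Those coming from the $Y$ bracket have size $O(\eps^m/N)$. After finitely many steps, $H$ commutes with $\E$ up to any prescribed power of $\eps$. These steps move $W$ by $O(\eps)$ and $Y$ by $O(\eps^2/N)$, and they preserve $|W_j^+|^2-|W_j^-|^2$. As $N$ is a constant multiple of a fixed power of $1/\eps$, we may arrange that $\dot\E=O(\eps^{10}/\Omega)$. Moreover,
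\[
\dot Y=X_{H_\flat}+\eps\E X_c+O(\eps^2).
\]
Part (a) of Theorem~\ref{T:cascade} now follows by a continuity argument.

It remains to compute the averaged Hamiltonian. Because $|b_j|^2-E_j^2$ is conserved, $\la P_0\ra$ equals $K_0$ up to conserved quantities. The coefficient of $\eps^3c$ is $\la P_1\ra+\frac12\la\{P_0,\chi\}_W\ra$, where
\[
\chi=\tfrac\kappa4\bigl[2\E D^{-1}B+D^{-1}(B^2-\la B^2\ra)\bigr].
\]
This coefficient is a polynomial of degree three in $E_j,b_j,\bar b_j$. Its monomials are invariant under $D$, so they are either functions of the $E_j$ and $|b_j|^2$, or multiples of $b_{j-1}^2\bar b_j$ and its conjugate.

To find the latter, we discard all terms containing a factor $E_j$. The bracket $\{b_j,\bar b_j\}_W$ is a multiple of $E_j$, and $\la\{\sum\delta_jE_j,\chi\}_W\ra=0$. So we need only the average of $-\partial_\E P_0\,D\chi+\partial_\E\chi\,DP_0$ at $\E=0$. It equals
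\[
-\tfrac{\kappa^2}8\la B^3\ra+\tfrac{\kappa^2}8\la D^{-1}B\cdot D(B^2)\ra=-\tfrac{\kappa^2}4\la B^3\ra .
\]
Since $\la B^3\ra=\frac34\sum\Re(b_{j-1}^2\bar b_j)$, we obtain the coefficient in \eqref{Kform}.

Finally, we reduce by the symmetries, using the invariant variables
\[
\xi_j=W_j^-\,\frac{W_j^+}{|W_j^+|}\,\Bigl(\frac{\bar b_0}{|b_0|}\Bigr)^{2^j},\qquad 1\leq j\leq L.
\]
They satisfy the first equation in \eqref{reduced}, with $\E$ frozen at its initial value. The conserved quantities differ from their nominal values by $O(\eps)$, which only changes $G$ and $K_2$. Initially $v_{-\lambda_j}=0$ for $j\geq1$, and the true speed is $c+O(\eps)$. Hence $\xi(0)=O(\eps)$.
\end{proof}

For a general law $c^2=m(\|\nabla q\|^2)$, the same computation gives $\frac{m''}{12m^2}-\frac{(m')^2}{8m^3}$ as the coefficient of $\la B^3\ra$. It vanishes identically exactly when $m^{-1/2}$ is affine, which is Pohozaev's case.

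\section{Equilibria of the chain}\label{S:4}

The goal of this section is to describe the equilibrium of $K(\cdot,Y)$ near the minimizer $E^*$, uniformly as $\kappa$ crosses the thresholds $\kappa_j$.

We cut the range of $\kappa$ at the midpoints $\frac12(\kappa_j+\kappa_{j+1})$, $1\leq j<L$, and work in a slight enlargement of the piece belonging to $\kappa_j$. In the setting of Theorem~\ref{T:cascade}(b), only the first piece occurs, and $\kappa$ stays away from $\kappa_1$. Fix a real $Y_0$ near the orbit of $u^\flat$, and put
\[
\Delta=\kappa(Y_0)-\kappa_j,\qquad \rho=|\Delta|+\eps^{2/3}.
\]
The lines $1\leq i<j$ are called \emph{locked}, and the lines $i>j$ are called \emph{free}. Line $j$ is locked if $\Delta\geq\eps^{2/3}$ and free otherwise. When $\Delta\approx\eps^{2/3}$, either description may be used. Define
\[
\nu_i=\sqrt\eps\ \ (i<j),\qquad \nu_i=1\ \ (i>j),\qquad
\nu_j=\begin{cases}\rho&\text{if $j$ is free,}\\ \eps^{1/2}\rho^{1/4}&\text{if $j$ is locked.}\end{cases}
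\]
Note that $\eps^{2/3}\lesssim\nu_i\lesssim1$ for all $i$, and that $\nu_j\lesssim\rho$.

For locked lines we use polar coordinates $\xi_i=\sqrt{I_i}\exp(-i\varphi_i)$, and we set $\varphi_0=0$. Displacements from a given point are measured by
\[
z_i=\nu_i^{-1/2}\delta I_i-i\nu_i^{1/2}\delta\varphi_i\quad\text{(locked)},\qquad z_i=\delta\xi_i\quad\text{(free)},
\]
and by
\[
Q=\sum\nu_i|z_i|^2 .
\]
The $z_i$ are canonical up to fixed constant factors. When we complexify, $z$ and $\bar z$ are treated as independent.

\begin{lemma}\label{L:equil}
There are $c_0>0$ and a critical point $\xi^*(Y)$ of $K(\cdot,Y)$, holomorphic for $|Y-Y_0|\leq c_0\rho$ and real for real $Y$, with the following properties.

{\upshape(a)} We have $E_i(\xi^*)=E_i^*(\kappa)+o(1)$ for real $Y$. In the $z$ coordinates, $|\partial_Y\xi^*|\lesssim\eps^{-1/3}$.

{\upshape(b)} In coordinates centered at $\xi^*(Y)$, we have $K-K(\xi^*)=K^{(2)}+K^{(3)}$. Here $K^{(2)}$ is quadratic, $|K^{(2)}|\lesssim Q$, and $K^{(2)}\gtrsim Q$ for real arguments. The remainder is holomorphic and satisfies
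\begin{equation}\label{cubic}
|K^{(3)}|\lesssim\eps^{1/4}|z|^3\qquad\text{for } |z|\leq c_0\eps^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
We ignore the harmless factor $c$ in \eqref{Kform}.

\emph{Step 1: an approximate equilibrium.} As a function of $I$, $K_0$ is quadratic, with Hessian $\mathsf M=\kappa(\mathrm{Id}+\mathbf1\mathbf1^T)$. Set $I_i=0$ for $i>j$ and minimize over $I_1,\dots,I_{j-1}$. Up to a constant, this leaves
\[
-a(\kappa-\kappa_j)I_j+\tfrac12a'I_j^2\qquad\text{with } a,a'\approx1 .
\]
Let $\mathsf k>0$ be the value of $\frac3{16}\kappa^2\mathsf b_{j-1}^2\sqrt{C_j}$ at the minimizer with $I_j=0$. Let $x$ be the positive root of
\[
2a'x^3-2a(\kappa-\kappa_j)x=\eps\mathsf k .
\]
Then $x\approx\eps/\rho$ if line $j$ is free, and $x\approx\sqrt\rho$ if it is locked. In both cases $x\lesssim\sqrt\rho$, and the derivative of the cubic at $x$ is comparable to $\rho$.

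Let $\xi^0$ be the point with $\xi_j=x$, with $\xi_i=0$ for $i>j$, and with $\xi_i>0$ given by the minimization for $i<j$. It extends holomorphically to $|Y-Y_0|\leq c_0\rho$. On this ball, $x$ changes by a small fraction of itself and the $I_i$ change by $O(\rho)$. At $\xi^0$,
\begin{equation}\label{slopes}
\partial_{I_i}K_0=0\ \ (i<j),\qquad \partial_{I_j}K_0=\frac{\eps\mathsf k}{2x},\qquad \partial_{I_i}K_0\approx1\ \ (i>j).
\end{equation}

By construction, $\xi^0$ is critical for $K_0-\eps\mathsf k\Re\xi_j$. The other terms of order $\eps$ in \eqref{Kform} have vanishing $\varphi$-derivatives at $\xi^0$. Their derivatives are $O(\eps)$ in the locked $I_i$ and in $\xi_i$ for $i>j$, and $O(\eps x)$ in a free $\xi_j$. The term $\eps^2K_2$ contributes $O(\eps^{4/3}\sqrt Q)$ to the differential. Therefore
\begin{equation}\label{grad}
|dK(\xi^0)z|\lesssim\eps\sqrt Q .
\end{equation}

\emph{Step 2: the Hessian at $\xi^0$.} The contribution of $K_0$ is
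\[
\la\mathsf M\,\delta I,\delta I\ra+2\sum_{i\text{ free}}\partial_{I_i}K_0\,|\delta\xi_i|^2 .
\]
Here $\delta I_i=0$ for $i>j$, and $\delta I_j=2x\Re\delta\xi_j$ if $j$ is free. By \eqref{slopes}, this is comparable to $\sum_{\rm locked}\delta I_i^2+\sum_{\rm free}\nu_i|\delta\xi_i|^2$.

The coupling between lines $i-1$ and $i$, for locked $i$, is $-\eps\mathsf k_i\cos(\varphi_i-2\varphi_{i-1})$, where $\mathsf k_i=\frac3{32}\kappa^2|\mathsf b_{i-1}|^2|\mathsf b_i|$. Since $\eps\mathsf k_i\approx\nu_i^2$, these couplings contribute
\begin{equation}\label{springs}
\eps\sum_{i\text{ locked}}\mathsf k_i(\delta\varphi_i-2\delta\varphi_{i-1})^2\approx\sum_{i\text{ locked}}\nu_i^2\,\delta\varphi_i^2 .
\end{equation}
If $j$ is locked, differentiating the factor $\sqrt{I_j}$ in $\mathsf k_j$ twice adds a positive term of size $\eps\rho^{-3/2}\delta I_j^2\lesssim\delta I_j^2$. The mixed $I\varphi$ derivatives of these couplings vanish.

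Every other entry is $o(Q)$. The entry $\eps\,\delta\xi_j\,\delta\varphi_i$, for free $j$, has relative size $\sqrt{\eps/\rho}\leq\eps^{1/6}$. The entry $\eps x\,\delta\varphi_{j-1}^2$, also for free $j$, has relative size $x\lesssim\eps^{1/3}$. The remaining entries, including those of $\eps^2K_2$, have relative size $O(\eps^{1/3})$. So the Hessian is comparable to $Q$. The upper bound persists for complex $Y$. By Cauchy's estimate, the Hessian then stays close to its value at $Y_0$ once $c_0$ is decreased.

\emph{Step 3: higher-order terms.} To obtain \eqref{cubic} at $\xi^0$, it suffices to show that $K$ differs from its second-order Taylor polynomial by $O(\eps^{5/4})$ on the complex ball $|z|\leq c_0\eps^{1/3}$. On this ball,
\[
|\delta I_i|\lesssim\eps^{7/12}\ \text{(locked)},\qquad |\delta\varphi_i|\lesssim\eps^{1/12}\ (i<j),\qquad |\delta\xi_i|\lesssim\eps^{1/3}\ \text{(free)} .
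\]
The cubic and quartic terms of $K_0$ have the forms $\delta I\,\delta\xi^2$, $x\,\delta\xi^3$ (for free $j$) and $\delta\xi^4$. All of these are $O(\eps^{5/4})$.

Write $K-K_0=\eps f$, where $f$ is analytic in $\xi$ at unit scale. If $j$ is free, the Taylor remainder of $\eps f$ is $O(\eps\cdot\eps^{3/12})$. If $j$ is locked, the same bound holds for $\eps f|_{\xi_j=0}$. The difference $\eps f-\eps f|_{\xi_j=0}$ is $O(\eps\sqrt\rho)=O(\nu_j^2)$ on a polydisc whose radius is comparable to $\rho$ in $I_j$ and to $1$ in the other variables. Relative to these radii, all displacements are $O(c_0\eps^{1/3}\nu_j^{-1/2})$. The Taylor remainder of this difference is thus $O(\eps\sqrt{\nu_j})=O(\eps^{5/4})$.

\emph{Step 4: the exact equilibrium.} We have $|z|\lesssim\eps^{-1/3}\sqrt Q$. By Step~3, in the norm $\sqrt Q$ the Hessian has Lipschitz constant $O(\eps^{-3/4})$ on a ball of radius comparable to $\eps^{2/3}$. By \eqref{grad} and Newton's method, there is a locally unique critical point $\xi^*$ at distance $O(\eps)$ from $\xi^0$. It is holomorphic in $Y$. The Hessians at $\xi^*$ and $\xi^0$ differ by $O(\eps^{1/4})Q$, which proves (b).

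As $Y$ ranges over its ball, $\xi^*$ moves by $O(\rho\eps^{-1/3})$ in the $z$ coordinates. Cauchy's estimate gives the derivative bound in (a). The first claim in (a) follows from the construction of $\xi^0$.
\end{proof}

By local uniqueness, $\xi^*$ does not depend on $Y_0$, or on which description is used where two of them overlap. By Lemma~\ref{L:quad}(a), the frequencies of $K^{(2)}$ can be labelled so that
\begin{equation}\label{modes}
\omega_i\approx\nu_i,\qquad |y|\approx|z|,\qquad Q\approx\sum\nu_i|y_i|^2 .
\end{equation}

\begin{lemma}\label{L:nonres}
The following holds for almost every $(F,C_0,\dots,C_L)$. Let $\eps\to0$ in such a way that $\rho\to0$ and $\nu_j/\sqrt\eps$ tends to $0$ or to $\infty$. Then for every $R$, eventually
\begin{equation}\label{nonres}
|\mathbf k\cdot\omega|\gtrsim_R\max\{\nu_i:\mathbf k_i\neq0\}\qquad\text{for all $\mathbf k\in\Z^L$ with $0<|\mathbf k|\leq R$.}
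\end{equation}
\end{lemma}

\begin{proof}
The frequencies form three groups, of sizes $1$, $\sqrt\eps$ and $\nu_j$, and the ratios of these sizes tend to $0$ or $\infty$. It suffices to show that each of the first two groups has a rationally independent limit after rescaling.

By Steps~2 and~4 above, the entries of $K^{(2)}$ coupling a line $i>j$ to another line are $o(Q)$. Lemma~\ref{L:quad}(a) allows us to drop them. The first group therefore converges to
\[
2^{i+1}c\,\bigl[\delta_i-\delta_j+\tfrac{\kappa_j}4(C_i-C_j)\bigr],\qquad i>j.
\]
Using $(\kappa_j,C_0,\dots,C_L)$ as parameters, we see that these numbers are almost always rationally independent.

If $\nu_j\gg\sqrt\eps$, then line $j$ is free. Its coupling to the locked lines has relative size $O(\eps\rho^{-3/2}+\sqrt{\eps/\rho})=o(1)$, so it may be dropped too. If $\nu_j\ll\sqrt\eps$, then all entries involving $z_j$ in the block $i\leq j$ are $o(\sqrt\eps)$. In both cases, the second group divided by $c\sqrt\eps$ converges to the frequencies of
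\[
\tfrac12\la\mathsf M\,\delta I,\delta I\ra+\tfrac12\sum_{i<j}\mathsf k_i(\delta\varphi_i-2\delta\varphi_{i-1})^2,
\]
taken on the lines $1\leq i<j$ at $\kappa=\kappa_j$. Their squares are the eigenvalues of $\mathsf B\operatorname{diag}(\mathsf k_i)$, where $\mathsf B$ is positive definite and depends only on $\kappa_j$.

Now fix $\E,C_0,C_j,\dots,C_L$. This fixes $\kappa_j$, and it fixes $E_i^*(\kappa_j)$ for $i<j$. Since $|\mathsf b_i|^2=E_i^2-C_i^2$, the map $(C_i)_{1\leq i<j}\mapsto(\mathsf k_i)_{1\leq i<j}$ is a triangular local diffeomorphism. Up to signs, the coefficients of the characteristic polynomial are
\[
\sum_{|S|=m}\det(\mathsf B_S)\prod_{i\in S}\mathsf k_i,\qquad 1\leq m<j,
\]
where $\mathsf B_S$ runs over the principal submatrices. When $\mathsf k_1\gg\mathsf k_2\gg\cdots$, the term $S=\{1,\dots,m\}$ dominates. So the Jacobian of this polynomial map is not identically zero, and preimages of null sets are null. Rational independence therefore holds almost everywhere.
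\end{proof}

\section{Passage through the resonances}\label{S:5}

We now prove that the solution stays close to $\xi^*(Y(t))$. A \emph{window} is a time interval $|t-t_0|\leq c_1\rho$, where $\rho$ is evaluated at $Y_0=Y(t_0)$ and $c_1$ is small. On a window we use the coordinates $z$ centered at $\xi^*(Y(t))$, with the $\nu_i$ frozen. By \eqref{reduced} and Lemma~\ref{L:equil}(a),
\begin{equation}\label{moving}
\dot z=\Omega X_{\mathcal K}(z)+O(\eps^{5/3}),\qquad \mathcal K=K^{(2)}+K^{(3)}+\ell .
\end{equation}
Here $\ell$ is the linear Hamiltonian that generates translation by $-\Omega^{-1}V\cdot\partial_Y\xi^*$. It is holomorphic in $Y$. Since $\Omega\geq\eps^{-2}$,
\begin{equation}\label{ell}
|\ell|\lesssim\eps^{5/3}|z|\lesssim\eps^{4/3}\sqrt Q .
\end{equation}

Our first estimate applies on every window, but it loses a constant factor.

\begin{lemma}\label{L:energy}
If $\sqrt Q\leq A$ at the start of a window, where $\eps\leq A\leq\eps^{99/100}$, then $\sqrt Q\lesssim A$ throughout the window.
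\end{lemma}

\begin{proof}
As long as $\sqrt Q\leq\eps^{49/50}$, \eqref{cubic} gives $|K^{(3)}|\lesssim\eps^{-3/4}Q^{3/2}=o(Q)$. With \eqref{ell}, this shows that $\mathcal K+A^2\approx Q+A^2$. Cauchy's estimate gives $|\partial_Y\mathcal K|\lesssim\rho^{-1}(Q+A^2)$. We also have $|\nabla_z\mathcal K|\lesssim\sqrt Q+A$. Thus \eqref{moving} yields
\[
\bigl|\tfrac d{dt}\mathcal K\bigr|\lesssim\rho^{-1}(\mathcal K+A^2).
\]
The window has length $O(\rho)$, so Gronwall's inequality and continuity finish the proof.
\end{proof}

The second estimate needs \eqref{nonres}, but it has no multiplicative loss.

\begin{lemma}\label{L:action}
Let $r=\eps^{3/4-1/50}$. There is $R$, depending only on $\gamma$, with the following property. Suppose that \eqref{nonres} holds at the center of a window and that $|y|\leq r$ at its start. Then each $|y_i|$ changes by $O(\eps)$ on the window.
\end{lemma}

\begin{proof}
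By Lemma~\ref{L:quad}(b) and \eqref{modes}, the normal modes can be chosen to depend holomorphically on $Y$ for $|Y-Y_0|\lesssim\rho$, through a bounded linear change of variables. Each $\omega_i$ varies by only a small fraction of itself on this ball. So, after shrinking the ball and the window, we have $|\mathbf k\cdot\omega(Y)|\gtrsim\eps^{2/3}$ for $0<|\mathbf k|\leq R$.

We differentiate changes of variables along $V$. The error $\dot Y-V=O(\eps^2)$ then adds only $O(\eps^2r/\rho)$ to the equation, and this is absorbed by the error in \eqref{moving}. In the variables $y$, the Hamiltonian is $\sum\omega_i|y_i|^2+P$. The perturbation $P$ consists of $K^{(3)}$, of $\ell$, and of a quadratic term of size $(\Omega\rho)^{-1}|y|^2$ caused by the motion of the frame. On the complex ball $|y|\leq4r$,
\[
|P|\lesssim\eps^{1/4}r^3+\eps^{5/3}r+\eps^{4/3}r^2\lesssim\eps^{5/3}r .
\]
The function $P$ is holomorphic on a ball of radius comparable to $\eps^{1/3}\gg r$. We may therefore replace it by a Taylor polynomial of fixed degree, at the cost of any prescribed power of $\eps$.

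We remove the monomials that are not functions of the $|y_i|^2$. The generating function $\chi$ has size $O(\eps r)$, so it displaces points by $O(\eps)$. The new Poisson brackets are smaller than $P$ by a factor $O(\eps/r)=O(\eps^{1/4})$. The dependence on $Y$ contributes
\[
\Omega^{-1}V\cdot\partial_Y\chi=O(\eps^{4/3}\cdot\eps r),
\]
which is smaller still.

Repeat this step on slightly smaller domains, truncating the Lie series each time. After a number of steps depending only on $\gamma$, the remaining nonresonant terms contribute $O(\eps^{10})$ to the equation, even after multiplication by $\Omega$. All the monomials we removed have bounded degree, and this determines $R$.

The resonant terms preserve each $|y_i|$, and the error in \eqref{moving} changes $|y_i|$ by $O(\eps^{5/3})$. Undoing the changes of variables costs $O(\eps)$. In particular, the solution stays in the ball where these estimates hold.
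\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cascade}]
Part (a) was proved in Proposition~\ref{P:reduce}. At time zero, both $\xi$ and $\xi^*$ are $O(\eps)$, so $\sqrt Q\lesssim\eps$. In part (b) we have $\rho\approx1$ throughout, so finitely many applications of Lemma~\ref{L:energy} suffice.

For (c), let $t_j$ be the first time at which $\kappa_\flat=\kappa_j$. While $\kappa$ lies in the $j$th piece, $\rho\approx|t-t_j|+\eps^{2/3}$. So a stretch on one side of $t_j$ with $\rho_1\leq\rho\leq\rho_2$ is covered by $O(1+\log(\rho_2/\rho_1))$ windows. Fix a small $\theta>0$ and divide the $j$th piece into five consecutive stretches:
\begin{enumerate}
\item $\Delta<0$ and $\rho\geq\eps^\theta$;
\item $\Delta<0$ and $\eps^{1/2-\theta}\leq\rho\leq\eps^\theta$;
\item $\Delta<0$ and $\eps^{1/2+\theta}\leq\rho\leq\eps^{1/2-\theta}$;
\item from $\Delta\approx-\eps^{1/2+\theta}$ to $\Delta\approx\eps^{4\theta}$;
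\item $\Delta\gtrsim\eps^{4\theta}$.
\end{enumerate}
We assume, as a bootstrap hypothesis, that $\sqrt Q\leq\eps^{99/100}$.

Stretches (1), (3) and (5) contain $O(1+\theta\log\frac1\eps)$ windows. By Lemma~\ref{L:energy}, they increase $\sqrt Q+\eps$ by a factor $O(\eps^{-C\theta})$, with $C$ independent of $\theta$.

On stretches (2) and (4), Lemma~\ref{L:nonres} applies. At the start of each, every $\nu_i$ is at least of size $\eps^{1/2+\theta}$. So \eqref{modes} gives $|y|\ll r$ when $\theta\leq\frac1{100}$. By Lemma~\ref{L:action}, each $|y_i|$ changes by $O(\eps\log\frac1\eps)$ over the whole stretch. Here we use that $|y_i|$ does not depend on the window. In (4) we must also switch once to polar coordinates for line $j$. This happens where $|\xi_j^*|\approx\eps^{1/3}$. The switch is canonical, so it changes each $|y_i|$ by $O(r^2\eps^{-1/3})=O(\eps)$.

On both stretches, no $\nu_i$ exceeds a constant multiple of its value at the start. Indeed, $\nu_j$ decreases in (2), while in (4) it falls from $\eps^{1/2+\theta}$ to $\eps^{2/3}$ and then returns to $\eps^{1/2+\theta}$. By \eqref{modes}, these stretches increase $\sqrt Q+\eps$ by a factor $O(\log\frac1\eps)$.

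After all $L$ pieces, $\sqrt Q\lesssim\eps^{1-C'\theta}\log^{2L}\frac1\eps$, with $C'$ independent of $\theta$. Taking $C'\theta<\frac1{200}$ closes the bootstrap. Hence $E_i-E_i(\xi^*)\to0$, and in particular $E_0$ stays away from $|C_0|$. Lemma~\ref{L:equil}(a) now gives the result.
\end{proof}

\section{Random data}\label{S:6}

We prove Theorems~\ref{T:1} and~\ref{T:2} together. For the first we take $m_k=\log k$, and for the second we take $m_k=\sqrt{\log k}$.

\subsection*{Choosing the variances}
We construct $M_1<M_2<\cdots$ and the $a_n$ by induction. Let $u^k$ be the solution with amplitudes $a_ng_n$ for $|n|\leq M_k$, and let $c_k$ be its speed. We begin with $M_1=1$ and $a_n=1$ for $|n|=1$.

Suppose that stage $k-1$ is complete. We choose a tolerance $\tau_k\leq\frac12\tau_{k-1}$, with $\tau_1=1$; it may be as small as we wish. We add a chain to $u^\flat=u^{k-1}$, with $h=k^{-4}$ and
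\[
\alpha_0=\frac{2g_N}{\sqrt{m_k}},\qquad \alpha_-=\frac{2g_{-N}}{\sqrt{m_k}},\qquad \alpha_j=2^{-L/2}g_{\lambda_j}\quad(1\leq j\leq L).
\]
The joint law of these variables and $u^{k-1}$ does not depend on $N$. With $G_k=|g_N|^2+|g_{-N}|^2$, we have
\[
\tfrac F4\kappa_\flat(t)=\Lambda_k(t):=\frac{G_k}{m_k}\cdot\frac{c_{k-1}(0)}{c_{k-1}(t)^3}.
\]
Let $T_k\in[0,\infty]$ be the first nonnegative time at which $\Lambda_k\geq1$. Write $s_k=s-\frac{s-1}k$.

We claim that the parameters can be chosen so that, outside an event of probability $\tau_k$, the following four statements hold.
\begin{enumerate}
\item[(i)] For $|t|\leq k$,
\[
\|P_{\leq M_{k-1}}u^k-u^{k-1}\|_{\H^s}+\|P_{>M_{k-1}}u^k\|_{\H^{s_k}}\leq\tau_k .
\]
\item[(ii)] If $T_k>0$, then for $0\leq t\leq\min\{k,T_k\}$,
\[
\|P_{>M_{k-1}}u^k(t)\|_{\H^s}^2\leq3k^{-4}c_{k-1}(0)\,c_{k-1}(t)\bigl(4G_k/m_k+1\bigr).
\]
\item[(iii)] If $0<T_k<k$, then $\|u^k(t)\|_{\H^s}\geq k$ for some $0\leq t\leq\min\{k,T_k+\frac1k\}$.
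\item[(iv)] For some deterministic $\varsigma_k>0$, we have $\min_{[0,\pi/N]}c_k\leq c_k(0)-\varsigma_k$.
\end{enumerate}

First we choose $\zeta$. The variable $G_k$ has a density and is independent of $u^{k-1}$. By Sard's theorem, $1$ is almost surely a regular value of $\Lambda_k$. Also $|C_0|<F$ almost surely. So if $\zeta$ is small, two things hold with high probability. The first inequality in \eqref{hyp} is satisfied. And whenever $0<T_k<k$, the function $\Lambda_k$ rises from $1$ to $1+3\zeta$ with positive derivative before time $\min\{k,T_k+\frac1k\}$.

Next we choose $L$ so large that $k^{-4}2^{L\gamma}\eta\geq k^2$. Increasing $L$ if necessary, the rest of \eqref{hyp} and the bound $\sum_{j\geq1}2^{j\gamma}|\alpha_j|^2\leq1$ hold with high probability. Given $u^{k-1}$, the parameters $(F,C_0,\dots,C_L)$ have a density. So they almost surely avoid the null set in Theorem~\ref{T:cascade}.

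Now let $N\to\infty$, keeping the other new amplitudes equal to zero for the moment. By \eqref{norms} and $\lambda_j^\gamma\eps\to k^{-4}2^{j\gamma}$, parts (a), (b) and (c) of Theorem~\ref{T:cascade} give (i), (ii) and (iii) respectively, with room to spare. They do so for almost every sample in the events just described, once $N$ is large. Hence they do so with high probability for one large $N=N_k$.

For (iv), we use the variables of Proposition~\ref{P:reduce}. On $[0,\pi/N]$, the low modes move by $O(1/N)$, and $b_j=O(\eps)$ for $j\geq1$. Thus
\[
\|\nabla q(t)\|^2-\|\nabla q(0)\|^2=\tfrac{\eps}{c_\flat(0)}\Re\bigl[b_0(0)\bigl(\exp(-2iNc_\flat(0)t)-1\bigr)\bigr]+O(\eps^2).
\]
The minimum of the real part is $-|b_0(0)|-\Re b_0(0)$. As $N\to\infty$, this converges to a quantity that is almost surely negative. This gives (iv).

Finally, let $M_k=\lambda_L$. We give the unused modes with $M_{k-1}<|n|\leq M_k$ positive values $a_n$. By continuous dependence for ODEs, (i)--(iv) persist if these values are small enough. This proves the claim.

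We impose some further smallness at the next stage. Apply Lemma~\ref{L:compare}(b) with $M=M_k$, $T=k$ and $\tau=\tau_k$, and with a compact set of probability at least $1-\tau_k$. Call the resulting constant $\beta_k$; we may assume $\beta_k\leq1$. We require that
\begin{equation}\label{next}
\tau_{k+1}\leq\tfrac15\varsigma_k,\qquad N_{k+1}^{-1/k}\leq\beta_k,\qquad a_n\leq\beta_k\exp(-|n|^2)
\end{equation}
for the unused modes of stage $k+1$. At stage $2$ we require only $a_n\leq\exp(-|n|^2)$, together with the choice of $\tau_2$ made below. The chain at stage $k$ contributes $O(k^{-4})$ to $\sum|n|^\gamma a_n^2$. So this sum is finite, as \eqref{data} requires.

\subsection*{Existence and uniqueness}
By the Borel--Cantelli lemma, almost surely (i)--(iv) hold for all large $k$. By (i), the solutions $u^k$ converge in $C([-T,T];\H^\sigma)$ for all $T$ and all $\sigma<s$. The limit $u$ is a solution with the data \eqref{data}. For large $k$,
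\begin{equation}\label{tail}
\|u-u^k\|_{\H^1}\leq2\tau_{k+1}\quad\text{and}\quad\|P_{\leq M_k}u-u^k\|_{\H^s}\leq2\tau_{k+1}\quad\text{on $[-k,k]$.}
\end{equation}

Let $\tilde u\in L^\infty(I;\H^\sigma)$ be a solution with the same data, where $\sigma>1$ and $I$ is bounded. All modes with $M_k<|n|<N_{k+1}$ are unused. By Lemma~\ref{L:compare}(a) and \eqref{next},
\[
\sup_I\|P_{>M_k}\tilde u\|_{\H^1}\lesssim N_{k+1}^{1-\sigma}+\beta_k\sum_{|n|>M_k}\exp(-|n|^2+C|n|)\,|g_n|=o(\beta_k)
\]
almost surely. Lemma~\ref{L:compare}(b) and Borel--Cantelli now give $P_{\leq M_k}\tilde u-u^k\to0$. Hence $\tilde u=u$. This proves Theorem~\ref{T:1}(a) for both choices of $m_k$.

\subsection*{The time of blow-up}
The $G_k$ are independent, and $\mathbb P(G_k>x)=(1+x)\exp(-x)$. By the two Borel--Cantelli lemmas, the set of limit points of $G_k/m_k$ is almost surely
\[
\mathcal A=[0,1]\ \text{ if } m_k=\log k,\qquad \mathcal A=[0,\infty]\ \text{ if } m_k=\sqrt{\log k}.
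\]
Let $\Phi(t)=c(0)/c(t)^3$. The functions $c_{k-1}(0)/c_{k-1}^3$ converge to $\Phi$ locally uniformly. Suppose that
\begin{equation}\label{cross}
x\,\Phi(0)<1<x\max_{[0,T]}\Phi\qquad\text{for some } x\in\mathcal A .
\end{equation}
Then there is $T'<T$ such that $0<T_k<T'$ for infinitely many $k$. By (iii) and \eqref{tail}, $u$ is unbounded in $\H^s$ on $[0,T]$.

\begin{proof}[Proof of Theorem~\ref{T:1}]
Almost surely $c(0)>1$, and so $\Phi(0)=c(0)^{-2}<1$. Under the hypothesis of (c), we have $\max_{[0,T]}\Phi>1$. Then \eqref{cross} holds with $x=1$, which proves (c).

Under the hypothesis of (b), we have $\max_{[0,T]}\Phi<1$. Since $\limsup G_k/m_k=1$, it follows that $T_k>T$ for all large $k$. By (i) and (ii),
\[
\sup_{[0,T]}\|u^k-u^{k-1}\|_{\H^s}\lesssim\tau_k+k^{-2}.
\]
This is summable, so $u\in C([0,T];\H^s)$. This proves (b).

It remains to show that blow-up has positive probability. A standing wave $q=y(t)\cos x_1$ released from rest satisfies $\ddot y=-c^2y$ with $c\geq1$. So it passes through $q=0$ by time $\pi/2$. Hence the event
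\[
\mathcal U=\bigl\{c_1(0)>4\ \text{ and }\ \min\nolimits_{[0,2]}c_1<\tfrac{11}{10}\bigr\}
\]
is a nonempty open set of amplitudes and has positive probability. Choose $\tau_2<\min\{\frac1{20},\frac12\mathbb P(\mathcal U)\}$. Then, with positive probability, $\mathcal U$ occurs and (i) holds for all $k\geq2$. On this event $|c-c_1|\leq\frac1{10}$ on $[0,2]$. Therefore
\[
\min_{[0,2]}c^3<\bigl(\tfrac65\bigr)^3<c(0). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
By (iv), \eqref{next} and \eqref{tail}, almost surely $\min_{[0,\pi/N_k]}c<c(0)$ for all large $k$. So $\max_{[0,T]}\Phi>\Phi(0)$ for every $T>0$. As $\mathcal A=[0,\infty]$, condition \eqref{cross} holds for every $T>0$. Thus $u$ is unbounded in $\H^s$ on every interval $[0,T]$. Since $u$ is continuous in $\H^1$, it is not even essentially bounded in $\H^s$ there. By uniqueness, no other solution lies in $L^\infty([0,T];\H^s)$.
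\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} A. Arosio and S. Panizzi, \emph{On the well-posedness of the Kirchhoff string}, Trans. Amer. Math. Soc. \textbf{348} (1996), 305--330.

\bibitem{BGGH} P. Baldi, F. Giuliani, M. Guardia, and E. Haus, \emph{Effective chaos for the Kirchhoff equation on tori}, arXiv:2303.00688.

\bibitem{BH} P. Baldi and E. Haus, \emph{On the normal form of the Kirchhoff equation}, arXiv:2006.01136.

\bibitem{Bernstein} S. Bernstein, \emph{Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{4} (1940), 17--26.

\bibitem{Bhatia} R. Bhatia, \emph{Positive Definite Matrices}, Princeton University Press, 2007.

\bibitem{BJ} R. Bhatia and T. Jain, \emph{On symplectic eigenvalues of positive definite matrices}, J. Math. Phys. \textbf{56} (2015), 112201.

\bibitem{BM} C. Boiti and R. Manfrin, \emph{A Kirchhoff equation with infinite conservation laws}, arXiv:2601.03095.

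\bibitem{Bringmann} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, arXiv:1809.00220.

\bibitem{BT1} N. Burq and N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. \textbf{173} (2008), 449--475.

\bibitem{BT2} N. Burq and N. Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. \textbf{16} (2014), 1--30.

\bibitem{CKV} L. Campos, R. Killip, and M. Vi\c{s}an, \emph{Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation}, arXiv:2608.25047.

\bibitem{FF} J. Fajans and L. Friedland, \emph{Autoresonant (nonstationary) excitation of pendulums, Plutinos, plasmas, and other nonlinear oscillators}, Amer. J. Phys. \textbf{69} (2001), 1096--1102.

\bibitem{GGgap} M. Ghisi and M. Gobbino, \emph{Global solutions to the Kirchhoff equation with spectral gap data in the energy space}, arXiv:2208.05400.

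\bibitem{GGroad} M. Ghisi and M. Gobbino, \emph{A road map to the blow-up for a Kirchhoff equation with external force}, arXiv:2211.06711.

\bibitem{GGbill} M. Ghisi and M. Gobbino, \emph{Billiards, refraction, and blow-up for Kirchhoff equations}, arXiv:2609.14502.

\bibitem{HM} E. Haus and S. Marrocco, \emph{Quasilinear normal form for the Kirchhoff--Poho\v{z}aev equation}, arXiv:2607.29226.

\bibitem{Neishtadt} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984), 133--139.

\bibitem{OT} T. Oh and N. Tzvetkov, \emph{On probabilistic ill-posedness}, arXiv:2607.07628.

\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint, github.com/openai/math, 2026.

\bibitem{Poh} S. I. Pohozaev, \emph{A quasilinear hyperbolic Kirchhoff equation}, Differ. Uravn. \textbf{21} (1985), 101--108.

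\bibitem{YF} S. Yariv and L. Friedland, \emph{Autoresonant interaction of three nonlinear adiabatic oscillators}, Phys. Rev. E \textbf{48} (1993), 3072--3076.

\end{thebibliography}

\end{document}
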